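\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\VV}{\mathbb V}\renewcommand{\O}{\mathcal O}
\newcommand{\sZ}{\mathsf Z}\newcommand{\sH}{\mathsf H}\newcommand{\ee}{\mathbf e}
\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\VW}{\mathsf{VW}}\newcommand{\NL}{\mathsf{NL}}
\newcommand{\MQ}{\operatorname{MQ}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\RHom}{\mathbf R\!\operatorname{Hom}}\newcommand{\vir}{\mathrm{vir}}

\title[Vafa--Witten invariants of fibred surfaces]{Vafa--Witten invariants of fibred surfaces:\\ S-duality in all ranks}
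\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the S-duality transformation law for the $SU(r)$ Vafa--Witten series of a projective surface fibred in integral nodal curves of genus at least $3$. The polarization is close to the fibre, and the first Chern class has fibre degree prime to $r$. There is no restriction on $r$, $p_g$, $b_1$ or the Kodaira dimension, so the result applies to a blow-up of every nonsingular projective surface. The series include all monopole contributions, in particular those of the nested Hilbert schemes. We show that twisting the Higgs field by $k$ fibres produces a linear recurrent sequence of series, and that for large $k$ these series are given by Noether--Lefschetz numbers of spectral surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nested Hilbert schemes on a surface $S$, with the virtual classes of Gholampour--Sheshmani--Yau \cite{GSY20a}, occur as torus fixed loci in moduli spaces of Higgs sheaves \cite{GSY20b,TT20}. The integrals over all the fixed loci add up to the Vafa--Witten invariants of Tanaka--Thomas \cite{TT20}. The central prediction about these numbers is \emph{S-duality} \cite{VW94}: their generating series form a vector valued modular form of weight $-e(S)/2$.

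This has been verified where the series can be computed, notably for K3 surfaces \cite{TT17,JK22} and for $\PP^2$ in low rank \cite{VW94,M19}. For surfaces of general type there are conjectural formulas in ranks up to $5$ \cite{VW94,GKL21}. Arbesfeld--Kool--Laarakker \cite{AKL26} recently proved the part of the rank $2$ formula that comes from nested Hilbert schemes. In this paper we obtain S-duality in all ranks without evaluating the contribution of any individual fixed locus.

\subsection{S-duality on fibred surfaces}
Throughout, $\pi:S\to C$ is a morphism from a nonsingular complex projective surface to a nonsingular curve, \emph{all of whose fibres are integral, at worst nodal, and of arithmetic genus $g\ge3$}. Every nonsingular projective surface acquires such a fibration after blowing up the base points of a Lefschetz pencil of high degree. Let $F$ be the fibre class and put
$$K=K_S,\qquad e=e(S),\qquad \chi=\chi(\O_S),\qquad \sH=H^2(S,\ZZ)/\text{torsion}.$$

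Fix $r\ge2$. We call a class $c$ \emph{coprime} if $\gcd(c\cdot F,r)=1$. For coprime $c$, let $\VW(c,\Delta)$ be the rank $r$ Vafa--Witten invariant with first Chern class $c$ and discriminant $\Delta=2rc_2-(r-1)c^2$, for a polarization $H+nF$ with $n\gg0$. If $c$ is not algebraic we use twisted sheaves, as in \cite{JK22}. For $c\in\sH$ we average over the lifts of $c$ to $H^2(S,\ZZ)$. With $q=\ee(\tau):=\exp(2\pi i\tau)$, the Vafa--Witten series is
\begin{equation}\label{series}
\sZ_c=\sum_\Delta(-1)^{\Delta-(r^2-1)\chi}\,\VW(c,\Delta)\,q^{\frac{\Delta}{2r}-\frac{re}{24}}.
\end{equation}
It depends only on $c$ modulo $r$. The transformation laws predicted by S-duality are
\begin{align}
\sZ_c(\tau+1)&=\ee\Big(-\frac{(r-1)c^2}{2r}-\frac{re}{24}\Big)\,\sZ_c(\tau),\label{T}\\
\sZ_c(-1/\tau)&=(-1)^{(r-1)\chi}\,r^{-b_2(S)/2}\,(\tau/i)^{-e/2}\sum_{w\in\sH/r\sH}\ee\Big(\frac{c\cdot w}{r}\Big)\,\sZ_w(\tau).\label{S}
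\end{align}

\begin{theorem}\label{thm1}
For every $r\ge2$ there are meromorphic functions $\sZ_c(\tau)$ on the upper half plane, indexed by $c\in\sH/r\sH$, which satisfy \eqref{T} and \eqref{S}, and whose $q$-expansions for all coprime $c$ are the series \eqref{series}. In particular, if $c$ is coprime and $\gcd(j,r)=1$, then
$$\sum_{m=0}^{r-1}\ee\Big(\!-\frac{jm}{r}\Big)\sZ_{c+mF}(-1/\tau)=(-1)^{(r-1)\chi}\,r^{1-\frac{b_2(S)}2}(\tau/i)^{-\frac e2}\!\!\sum_{w\cdot F\equiv j\ (r)}\!\!\ee\Big(\frac{c\cdot w}{r}\Big)\sZ_w(\tau),$$
and every term of this identity is a Vafa--Witten series.
\end{theorem}

The theorem covers composite ranks, irregular surfaces, and surfaces of general type with $p_g=0$. The choice of polarization is needed when $p_g=b_1=0$, since only mock modularity is expected in the other chambers. When $p_g>0$ and $c$ is algebraic, the invariants do not depend on the polarization \cite{KLT25}.

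Some parts of the full conjecture are not proved here. We do not identify the components with $c$ not coprime with invariants of semistable sheaves. We also do not descend from the blow-up to a minimal model, and we do not treat the $K$-theoretic refinement.

\subsection{Twisted Higgs fields}
Let $A$ be a line bundle of degree $k\in\ZZ$ on $C$, and let the Higgs field take values in
$$L=K\otimes\pi^*A.$$
This is the setting of the reduced local Donaldson--Thomas theory of \cite{GSY20b}. It gives series $\sZ_{k,c}$ with $\sZ_{0,c}=\sZ_c$ (Definition \ref{inv}). Theorem \ref{thm1} is deduced from the next two results.

\begin{theorem}\label{thm2}
For coprime $c$, the sequence $(\sZ_{k,c})_{k\in\ZZ}$ satisfies a nontrivial linear recurrence whose coefficients are Puiseux series in $q$, independent of $k$.
\end{theorem}

\begin{theorem}\label{thm3}
For $k\gg0$ and all coprime $c$,
\begin{equation}\label{NLformula}
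\sZ_{k,c}=(-1)^{(r-1)(c^2+\chi)}\,\frac{r^{b_1(S)}}{\prod_{i=2}^r i^{\,h^0(L^i)}}\cdot\frac{\Theta_{c+\binom r2L}}{\eta^{\varepsilon_k}},\qquad \varepsilon_k=r(e-K\cdot L+r^2L^2).
\end{equation}
Here $\eta$ is Dedekind's function, and $(\Theta_\mu)_{\mu\in\sH/r\sH}$ is a holomorphic vector valued modular form whose coefficients are Noether--Lefschetz numbers of spectral surfaces in the total space of $L$ (Proposition \ref{modular}).
\end{theorem}

The recurrence expresses $\sZ_c$ as a finite combination of the series \eqref{NLformula}, and its coefficients turn out to be modular too.

Theorem \ref{thm2} is an analogue of the invertibility of Seidel's shift operators \cite{S97}. It uses Nesterov's interpretation of Higgs sheaves as quasimaps \cite{N21,N23}, and a degeneration of the kind studied by Kuhn \cite{K23}. The idea that modularity comes from the lattice of a moving smooth surface goes back to \cite{MSW97}. For K3 fibrations it was carried out in \cite{MP13,GS18}.

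The main difficulty in Theorem \ref{thm3} is that spectral surfaces can be very singular, and even nonreduced. For $k\gg0$ we prove a strict inequality (Proposition \ref{strict}), similar to the Severi inequality for positively twisted Hitchin systems on curves \cite{CL16}. It removes the singular surfaces both from the theta integral of Kudla--Millson and from the virtual count. For the latter we reglue along a circle, a device suggested by Pardon's work on curves \cite{P23}. In rank $2$, modularity for twisted Higgs fields was predicted by Manschot--Moore \cite{MM21}.

\subsection{Notation and conventions}
\begin{enumerate}
\item We often omit pullback symbols, and we denote a line bundle and its first Chern class by the same letter.
\item A sequence indexed by $\ZZ$, with values in the field of Puiseux series over $\C$, is \emph{recurrent} if its translates span a finite dimensional space. Recurrence is preserved by linear combinations, by field automorphisms, by multiplication with geometric sequences, and by restriction to arithmetic progressions.
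\item Virtual classes of quasi-smooth derived analytic spaces are taken in Borel--Moore homology, as in \cite{P23}. They commute with Gysin pullback. If the underlying space is smooth, the virtual class is the Euler class of the obstruction bundle.
\end{enumerate}

\section{Higgs sheaves on fibred surfaces}

\subsection{Moduli spaces}
A class $c\in H^2(S,\ZZ)$ defines a $\mu_r$-gerbe on $S$. A \emph{$c$-sheaf} is a torsion free twisted sheaf $E$ of rank $r$ on this gerbe with $\det E\cong\O_S$ \cite{Y06,JK22}. If $c=c_1(\delta)$, this is the same as an ordinary sheaf with determinant $\delta$. The discriminant $\Delta=c_2(\mathbf R\mathcal Hom(E,E))$ is congruent to $-(r-1)c^2$ modulo $2r$.

For coprime $c$, let $N_k(c,\Delta)$ be the moduli space of $c$-sheaves with a trace free Higgs field $\phi:E\to E\otimes L$ that are stable on a general fibre.

\begin{lem}\label{bounded}
For fixed $k$ and $c$, the space $N_k(c,\Delta)$ is empty if $\Delta\ll0$. For each $\Delta$ and $n\gg0$, it is the moduli space of $(H+nF)$-semistable Higgs $c$-sheaves, and these are all stable.
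\end{lem}

\begin{proof}
For an $H$-semistable Higgs sheaf of rank at most $r$, the Harder--Narasimhan slopes of the underlying sheaf differ by bounded amounts. So Bogomolov's inequality bounds $\Delta$ from below. If slope semistability changes at $H+nF$, the Higgs sheaf is there an extension of two semistable ones of the same slope. Then
$$\frac\Delta r=\frac{\Delta_1}{r_1}+\frac{\Delta_2}{r_2}-\frac{\zeta^2}{rr_1r_2},\qquad \zeta\cdot(H+nF)=0,$$
where $\zeta=r_2c_1(E_1)-r_1c_1(E_2)$. By the Hodge index theorem and induction on the rank, the lower bound for $\Delta$ is uniform in $n\ge0$. Hence $-\zeta^2$ is bounded in terms of $\Delta$. Coprimality gives $|\zeta\cdot F|\ge1$, so $-\zeta^2\ge(H+nF)^2/(H\cdot F)^2$, which bounds $n$. Finally, any one Higgs sheaf is stable for $n\gg0$ if it is stable on a general fibre, and unstable for $n\gg0$ otherwise.
\end{proof}

It follows that the Hitchin map
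$$h:N_k(c,\Delta)\to B:=\bigoplus_{i=2}^rH^0(S,L^i)$$
is proper. The scaling action of $\C^*$ on $\phi$ therefore has compact fixed locus.

\subsection{Invariants}
As in \cite{TT20}, the obstruction theory has virtual tangent complex
\begin{equation}\label{tangent}
\operatorname{Cone}\big(\RHom(E,E)_0\xrightarrow{[\,\cdot\,,\phi]}\RHom(E,E\otimes L)_0\big)=\mathbf R\Gamma(C,\mathcal T),
\end{equation}
where $\mathcal T$ is the same cone formed relative to $\pi$. The complex $\mathcal T$ lies in degrees $[-1,1]$, and it is a vector bundle wherever the fibre is smooth and $(E,\phi)$ is stable on it. So the torsion free sheaf $h^{-1}(\mathcal T)$ vanishes, and $h^1(\mathcal T)$ is torsion. Thus the obstruction theory is perfect for every $k\in\ZZ$. The virtual dimension is $k(r^2-1)(g-1)$.

\begin{defi}\label{inv}
Let $\VW_k(c,\Delta)$ be the integral of $1$ over $[N_k(c,\Delta)]^{\vir}$, defined by virtual localization \cite{GP99}, with the equivariant parameter set equal to $1$. For $c\in\sH$ we average over the lifts of $c$, and we put
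$$\sZ_{k,c}=(-1)^{(r-1)(c^2+\chi)}\sum_\Delta\VW_k(c,\Delta)\,q^{\frac\Delta{2r}-\frac r{24}(e+L\cdot(L-K))}.$$
\end{defi}

By deformation invariance this depends on $A$ only through $k$. Note that $L\cdot(L-K)=k(2g-2)$.

\subsection{Proof of Theorem \ref{thm2}}
Fix a coprime $c\in H^2(S,\ZZ)$, and put
$$\mathsf Y_k=r^{-2g(C)}\sum_{m=0}^{r-1}\sum_\Delta\VW_k(c+mF,\Delta)\,q^{\Delta/2r}.$$
The group $\Pic(C)[r]$ acts freely on our moduli spaces. So $\mathsf Y_k$ counts Higgs sheaves on the gerbe $c$ whose determinant is pulled back from $C$, modulo $\Pic(C)$. These are the generically stable sections of the rigidified stack of Higgs sheaves on the fibres.

Choose $x\in C$ with smooth fibre $F_x$. Let $\cM_x$ be the moduli space of stable trace free Higgs bundles of rank $r$ on $F_x$ with fixed determinant of degree $c\cdot F$. It is smooth, with compact fixed locus.

\begin{prop}\label{degen}
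There are Laurent series $u_a,v_b$ in $q^{1/2r}$, with coefficients in the localized equivariant cohomology of $\cM_x$, such that
$$\mathsf Y_{a+b}=\int_{\cM_x}u_a\cup v_b\qquad\text{for all }a,b\in\ZZ.$$
\end{prop}

\begin{proof}
This is the degeneration formula for quasimaps. We follow \cite{L02,CKM14,N21,K23}. The singular fibres of $\pi$ play no role, because the degeneration takes place at $x$.

\textbf{Step 1:} \emph{(the degeneration)} Blow up $(x,0)$ in $C\times\mathbb A^1$. Extend $A$ so that it has degrees $a$ and $b$ on the two components of the central fibre $C\cup\PP^1$. An expansion of the central fibre is a chain
$$C'=C\cup R_1\cup\dots\cup R_l\cup\PP^1,$$
taken modulo scaling of the rational curves $R_i$. On $S\times_CC'$ we consider trace free Higgs sheaves that are flat over $C'$ and have determinant pulled back from $C'$, modulo $\Pic(C')$. We require them to be stable over the nodes and the generic points of $C'$, and to have $\Delta>0$ over each $R_i$. Expanding only one component at $x$ defines two relative moduli spaces in the same way, with evaluation maps to $\cM_x$.

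\textbf{Step 2:} \emph{(properness over the Hitchin base)} The discriminant is additive over the components. On the two ends it is bounded below by Lemma \ref{bounded}. Over $R_i$ the bundle $A$ is trivial. There, a nontrivial double dual or an elementary modification along a destabilizing quotient of a fibre lowers $\Delta$. These operations end with a morphism $R_i\to\cM_x$, for which $\Delta$ is the degree of an ample class. So $\Delta\ge0$ on $R_i$, with equality only for constant families. This gives boundedness and finite automorphism groups.

Consider a family over a punctured disc whose characteristic polynomial extends. Away from the nodes, Langton's theorem provides the limit. Near the nodes, the family defines a section of the relative moduli space of stable Higgs bundles, which is proper over its Hitchin base. Mark the points with unstable fibres, and take the stable map limit after a base change. It is a section over an expansion, with rational trees attached at smooth points. Contract the trees. This gives the family outside finitely many smooth points of $C'$. It extends over these points by taking the reflexive hull, and then the flat closure of the given subsheaf of the reflexive hull. Each step is forced, so the limit is unique. The same argument applies to the relative spaces. In particular, all fixed loci are proper.

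\textbf{Step 3:} \emph{(splitting)} Relative to the stack of expansions, the virtual tangent complex is $\mathbf R\Gamma(C',\mathcal T)$. At a node, $\mathcal T$ is the pullback of $T_{\cM_x}$. Gluing at that node is the fibre product over $\cM_x$, and the normalization sequence of the node shows that the obstruction theories are compatible with the diagonal of $\cM_x$. The central fibre of the stack of weighted expansions is the sum of the divisors indexed by the splittings of $\Delta$ \cite{L02}. So the virtual class specializes to the sum, over these splittings, of the diagonal Gysin pullbacks of the products of the relative classes. The formula follows, with $u_a$ and $v_b$ the generating series of the localized pushforwards of the relative classes.
\end{proof}

By Proposition \ref{degen}, the matrix $(\mathsf Y_{a+b})_{a,b\in\ZZ}$ has finite rank, so $(\mathsf Y_k)$ is recurrent. Since $c$ is coprime, the $r$ values of $m$ give distinct residues of $\Delta$ modulo $2r$. The term $m=0$ is therefore a linear combination of conjugates of $\mathsf Y_k$ under $q^{1/2r}\mapsto\ee(1/2r)q^{1/2r}$, and so it is recurrent. The normalization in Definition \ref{inv} is a geometric sequence in $k$. This proves Theorem \ref{thm2}.\qed

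\section{Spectral surfaces}

In Sections 3--5 we fix $k\ge2$ so large that $L$ is ample and $L^r$ is very ample. Let $\rho:X\to S$ be the total space of $L$, so that $K_X=A^{-1}$. A point $b\in B$ defines a spectral surface $\Sigma_b\subset X$, finite of degree $r$ over $S$. The fibres of $\Sigma_b\to C$ are spectral curves of arithmetic genus
$$\gamma=r^2(g-1)+1.$$
A general spectral surface is smooth and has only integral fibres, as one sees from a general cyclic cover.

\subsection{Smooth spectral surfaces}\label{smooth}
Let $\Sigma$ be a smooth spectral surface. Its normal bundle is $L^r=K_\Sigma\otimes A$, and
$$e(\Sigma)=r\big(e+(r-1)K\cdot L+r(r-1)L^2\big).$$
Writing $N=c_1(L^r|_\Sigma)$, we find
\begin{equation}\label{eps}
\varepsilon_k=e(\Sigma)+N\cdot(N-K_\Sigma)=e(\Sigma)+2kr^2(g-1).
\end{equation}

The polynomials of degree at most $r$ in the tautological section define a map from $X$ to a projective space with finite fibres. By the Lefschetz theorem for such maps \cite[II.1.2]{GM88}, $\pi_i(X,\Sigma)=0$ for $i\le2$. Hence $H_1(\Sigma,\ZZ)=H_1(S,\ZZ)$, and $\rho_*:H^2(\Sigma,\ZZ)\to H^2(S,\ZZ)$ is surjective.

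Let $P$ be the kernel of $\rho_*$ on $H^2(\Sigma,\ZZ)/\text{torsion}$. It is a polarized Hodge structure of rank $e(\Sigma)-e$. It is an even lattice, because $K_\Sigma$ is a pullback. Orthogonal projection $\xi\mapsto\xi_P$ identifies the classes with $\rho_*\xi=\mu\in\sH$ with a coset $P_\mu$ of $P$ in the dual lattice $P^*$. This gives
$$P^*/P\cong\sH/r\sH,\qquad (P_\mu,P_\nu)\equiv-\mu\cdot\nu/r\pmod\ZZ.$$

Let $\ell$ be a line bundle of class $\xi$ on $\Sigma$, and let $I$ be an ideal of colength $n$. The relative Todd class of $\Sigma\to S$ is $\frac1r\sum_{j=0}^{r-1}\exp(-jL)$. So for $E=\rho_*(I\otimes\ell)$, Riemann--Roch gives
\begin{equation}\label{GRR}
c_1(E)=\rho_*\xi-\binom r2L,\qquad \frac{\Delta}{2r}=n-\frac{\xi_P^2}2-\frac{r(r^2-1)}{24}L^2.
\end{equation}

Put
$$V=\bigoplus_{j=1}^{r-1}H^2(S,L^{-j})\subset H^2(X,\O_X),\qquad p=\dim V=\sum_{j=1}^{r-1}\chi(L^{-j}).$$
For $b\in B$ and $\alpha\in V$, let $\alpha^b=\alpha-\frac1r\operatorname{tr}_{\Sigma_b/S}\alpha$. If $\Sigma_b$ is smooth, $\alpha\mapsto\alpha^b$ identifies $V$ with $P^{0,2}$. By Kodaira vanishing and Riemann--Roch, the virtual dimension of $N_k(c,\Delta)$ equals $\dim B-p$.

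\subsection{Singular spectral surfaces}
For $z\in B$, let $Y=\bigsqcup Y_i$ be a resolution of the reduced surface underlying $\Sigma_z$, and put
$$p_z=h^0(K_Y)-p_g(S).$$

\begin{prop}\label{strict}
Let $W\subset B$ be an irreducible subvariety parameterizing singular surfaces, and let $z\in W$ be general. Then $\operatorname{codim}W>p-p_z$.
\end{prop}

\begin{proof}
Using translations by $H^0(L)$, we may replace $B$ by the space $B'=H^0(L)\times B$ of all spectral surfaces, and $W$ by $H^0(L)\times W$. For smooth $\Sigma$ we have $\dim B'=h^0(K_\Sigma\otimes A)$.

\textbf{Step 1:} \emph{(the weak inequality)} Resolve simultaneously over an \'etale neighbourhood of $z$ in $W$. Let $\Omega$ be the nowhere vanishing section of $K_X\otimes A$. Pulling $\Omega$ back to the resolved family and contracting it with tangent vectors gives a linear map
\begin{equation}\label{KS}
T_zW\to H^0(Y,K_Y\otimes A).
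\end{equation}
It is injective, since a vector in its kernel moves no component of $\Sigma_z$ to first order.

Let $f:Y\to C$ be the projection, and let $\gamma_Y$ be the rank of $f_*K_Y$. Koll\'ar's theorem \cite{K86} gives $H^1(f_*K_Y\otimes A)=0$ whenever $\deg A>0$. Hence
\begin{equation}\label{RR}
h^0(K_Y\otimes A)=h^0(K_Y)-h^1(f_*K_Y)+k\gamma_Y.
\end{equation}
The sheaf $\pi_*K$ is a direct summand of $f_*K_Y$, so $h^1(f_*K_Y)\ge h^1(\pi_*K)$. Equality holds for smooth $\Sigma$, because the other summands $\pi_*(K\otimes L^j)$ have no $H^1$. Comparing \eqref{RR} for $Y$ and for $\Sigma$, we get
\begin{equation}\label{weak}
\dim B'-h^0(K_Y\otimes A)\ge p-p_z+k(\gamma-\gamma_Y).
\end{equation}

\textbf{Step 2:} \emph{(singular general fibre)} Suppose that the general fibre of $\Sigma_z\to C$ is singular. Its components are spectral curves of degrees $r_i$ with $\sum r_i\le r$, and their geometric genera add up to $\gamma_Y$. If the fibre is integral, then $\gamma_Y<\gamma$. Otherwise $\gamma_Y\le\sum(r_i^2(g-1)+1)<\gamma$. In both cases \eqref{KS} and \eqref{weak} prove the claim.

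\textbf{Step 3:} \emph{(smooth general fibre)} Now $\gamma_Y=\gamma$. If $\Sigma_z$ has only $A_n$ singularities, then $p_z=p$ and there is nothing to prove. Otherwise, let $\Gamma$ be a fibre of $\Sigma_z$ through a worse singularity, lying over $x\in C$.

The spectral curves over a given point of $C$ form a vector space of dimension $\gamma$. We claim that the pairs $(x,\Gamma)$ that can occur form a set of dimension at most $\gamma-1$. If $F_x$ is smooth, then $\Gamma$ is not nodal, since otherwise $\Sigma_z$ would be locally of the form $uv=t^n$. A singular point that is not a node imposes four conditions, namely the vanishing of the equation, of its two derivatives and of its Hessian. They are independent because $K_{F_x}$ is base point free and $K_{F_x}^r$ separates $2$-jets. The point varies in a surface, so such curves have codimension at least $2$, while $x$ varies in a curve. If $F_x$ is singular, there are finitely many choices for $x$. A general $\Gamma$ is then \'etale over the nodes of $F_x$ and smooth elsewhere, and $\Sigma_z$ is smooth along such a fibre. This proves the claim.

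So through $z$ there passes a subfamily $W'\subset W$, of codimension at most $\gamma-1$, on which $(x,\Gamma)$ is constant. We show that \eqref{KS} maps $T_zW'$ into $H^0(K_Y\otimes A(-x))$. Let $t$ be a coordinate at $x$, and pull back $\Omega/t$ to the resolved family over a curve in $W'$. Locally on $X$, up to a unit, $\Omega/t$ is
$$\frac{dt}t\wedge du\wedge dy\qquad\text{or, where }t=uv,\qquad\frac{du}u\wedge\frac{dv}v\wedge dy,$$
with $y$ a coordinate on the fibres of $\rho$. The pullback has at most logarithmic poles along $t=0$, and each component of this divisor maps into the fixed curve $\Gamma$. In the first chart, the residue is a multiple of the restriction of $du\wedge dy$, so it vanishes. A component that maps into $u=v=0$ maps to a point, because $\Gamma$ is finite over $F_x$. Then $y$ is constant on it, and the residue vanishes again. Thus the pullback of $\Omega/t$ is holomorphic, as required.

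Since $k\ge2$, formula \eqref{RR} also applies to $A(-x)$, and gives
$$\dim W\le(\gamma-1)+h^0(K_Y\otimes A)-\gamma.$$
Together with \eqref{weak}, this finishes the proof.
\end{proof}

\subsection{A compact test family}\label{test}
Let $m_i$ be the multiplicity of $Y_i$ in $\Sigma_z$, and write $(a,a')_z=\sum m_i\int_{Y_i}a\cup a'$. Let $\Lambda_z\subset H^2(\Sigma_z,\Q)$ be the orthogonal complement of $H^2(S,\Q)$. It is a mixed Hodge substructure. Let $U_z\subset\Lambda_z\otimes\C$ be the step $\cF^2$ of its Hodge filtration. Since $\cF^2H^2(\Sigma_z)=H^0(K_Y)$, we have $\dim U_z=p_z$. Since $H^2(\O_{\Sigma_z})\to H^2(\O_Y)$ is surjective, so is
\begin{equation}\label{surj}
V\to U_z^*,\qquad\alpha\mapsto(\alpha^z,-)_z.
\end{equation}

Stratify the locus of singular surfaces into finitely many smooth $\C^*$-invariant pieces. We may assume that on each piece the $\Lambda_z$ form a local system, the $U_z$ form a holomorphic subbundle, and \eqref{surj} is a map of vector bundles. Proposition \ref{strict} applies to each stratum. For the origin it gives $\dim B>p$.

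Define an equivariant map $\C^{p+1}\to B$ by sending each coordinate of weight $i$ to the $i$-th power of a general linear form. The preimages of the strata then have the expected codimension. Dividing by $\C^*$, we obtain a family of spectral surfaces over
$$T=\PP^p,$$
which locally on $T$ is a family in $X$. Let $T^\circ$ be the locus of smooth surfaces. After refining the stratification,
\begin{equation}\label{key}
T\setminus T^\circ\text{ is a finite union of smooth strata }W\text{ with }\dim W<p_z\text{ for }z\in W.
\end{equation}
The representation $V$ defines a vector bundle $\VV$ of rank $p$ on $T$, equal to $P^{0,2}$ on $T^\circ$. From now on we drop the superscript in $\alpha^b$.

Let $N_T$ be the base change of $[N_k(c,\Delta)/\C^*]$ along $T\to[B/\C^*]$. It is proper, of virtual dimension $0$. The equivariant class $h_*[N_k(c,\Delta)]^{\vir}$ is a multiple of the $p$-th power of the equivariant parameter. Computing this multiple by pullback to $T$ and by localization on $B$, we get
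\begin{equation}\label{degree}
\VW_k(c,\Delta)=\deg[N_T]^{\vir}\Big/\prod_{i=2}^ri^{\,h^0(L^i)}.
\end{equation}

\section{Noether--Lefschetz numbers}

\subsection{Hodge norms near a singular surface}
We write $|\cdot|$ for the Hodge norm. A neighbourhood of $\Sigma_z$ in $X$ retracts onto $\Sigma_z$. So each $u\in\Lambda_z\otimes\C$ defines a flat section of $P_\C$ on the part of $T^\circ$ near $z$, and this preserves the pairings.

\begin{lem}\label{norms}
Let $\alpha$ be a smooth section of $\VV$, and let $b\in T^\circ$ tend to $z\in T$.
\begin{enumerate}
\item The norms $|\alpha(b)|$ and $|u|$, for $u\in\Lambda_z$, remain bounded.
\item For $u\in U_z$ we have $|u-u^{2,0}|\to0$ and $(\alpha(b),u)\to(\alpha(z),u)_z$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{usc}
\limsup_{b\to z}|\alpha(b)|\le|\alpha(z)|_Y,
\end{equation}
where the right side is the Hodge norm on $Y$, weighted by the $m_i$. Represent $\alpha(b)$ by $(0,2)$-forms $a_b$ on $X$ that depend continuously on $b$. For any $(0,1)$-form $\vartheta$ on $X$, the norm $|\alpha(b)|$ is at most the $L^2$ norm of $a_b+\bar\partial\vartheta$ on $\Sigma_b$. This $L^2$ norm is continuous in $b$, as is the current of integration over $\Sigma_b$.

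Suppose that an $L^2$ form of type $(0,2)$ on $Y$ is orthogonal to all the $\bar\partial\vartheta$. It is then antiholomorphic wherever $Y$ embeds in $X$, and hence everywhere, being $L^2$. So the infimum over $\vartheta$ of the norm of $a_z+\bar\partial\vartheta$ is the norm of its harmonic part. This proves \eqref{usc}.

For $u\in\Lambda_z\otimes\C$, the map $\C\to\O$ extends $u^{0,2}$ to a holomorphic section of $\VV$ near $z$. The value of this section on $Y$ is $(u|_Y)^{0,2}$. Moreover,
$$(u,\bar u)=|u^{2,0}|^2+|u^{0,2}|^2-|u^{1,1}|^2$$
is constant. Applying \eqref{usc} to $u^{0,2}$ and $\bar u^{0,2}$ gives part 1. For $u\in U_z$ it gives $u^{0,2}\to0$ and $\limsup|u^{2,0}|^2\le(u,\bar u)$, so that $u^{1,1}\to0$.

Finally, $\alpha(z)$ is trace free, so $\alpha(z)|_Y=\bar u'|_Y$ for some $u'\in U_z$. By \eqref{usc} and what we have just proved, $|\alpha(b)-\bar u'|\to0$. This gives the last assertion.
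\end{proof}

\begin{defi}\label{generic}
A smooth section $\alpha$ of $\VV$ is \emph{generic} if:
\begin{enumerate}
\item over $T^\circ$, it is transverse to the local sections $\xi^{0,2}$ for all $\xi\in P^*$;
\item for each $z\notin T^\circ$, the functional $(\alpha(z),-)_z$ on $U_z$ is not induced by a rational functional on $\Lambda_z$.
\end{enumerate}
\end{defi}

Over a stratum $W$, condition 2 asks a section of $U^*$ to avoid countably many local sections. By \eqref{key}, the rank of $U^*$ exceeds $\dim W$. So by \eqref{surj} and Sard's theorem, there are arbitrarily small generic sections.

\begin{lem}\label{gap}
Let $\alpha$ be generic and let $m\in\Q$. Outside a compact subset of $T^\circ$, the norms $|\xi^{0,2}-\alpha|$, for $\xi\in P^*$ with $\xi^2=-2m$, are bounded below by a positive constant.
\end{lem}

\begin{proof}
Otherwise there are $b_n\to z\notin T^\circ$ and classes $\xi_n$ with $|\xi_n^{0,2}-\alpha(b_n)|\to0$. Since $\xi_n^2$ is fixed, $|\xi_n|$ is bounded. By Lemma \ref{norms}, the pairings of $\xi_n$ with a basis of $\Lambda_z$ are bounded, and they have bounded denominators. So along a subsequence the $\xi_n$ define a single rational functional on $\Lambda_z$. Its value on $u\in U_z$ is
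$$(\xi_n,u)=(\xi_n^{0,2},u)+(\xi_n,u-u^{2,0})\longrightarrow(\alpha(z),u)_z.$$
This contradicts condition 2.
\end{proof}

For generic $\alpha$ we can therefore define $\NL_\mu(m)$ as the finite signed count of pairs
$$b\in T^\circ,\quad\xi\in(P_\mu)_b,\qquad\text{with}\quad\xi^2=-2m,\quad\xi^{0,2}=\alpha(b).$$
We put $\Theta_\mu=\sum_m\NL_\mu(m)q^m$.

\subsection{Decay of theta forms}
Identify $P^{0,2}$ with the positive part of $P_{\mathbb R}$ by $\sigma\mapsto\sigma+\bar\sigma$. The Gauss--Manin connection $\nabla$ projects to a metric connection $\nabla^+$ on it, with curvature $R$. For a section $\sigma$, let $\MQ(\sigma)$ be the pullback by $\sigma$ of the Mathai--Quillen Thom form \cite{MQ86}, scaled to have Gaussian factor $\exp(-2\pi|\sigma+\bar\sigma|^2)$.

Up to constants, $\MQ(\sigma)$ is this Gaussian times the Berezin integral of $\exp(\nabla^+\sigma+R)$. For a path of sections we have $\partial_s\MQ(\sigma_s)=d\psi$, where $\psi$ is the same expression with an extra factor $\partial_s\sigma_s$ in the Berezin integral. We use the sections
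$$\sqrt v\,(\xi^{0,2}-\lambda\alpha),\qquad v>0,\quad0\le\lambda\le1.$$

Pass to a finite \'etale cover of $T^\circ$ with unipotent local monodromy. Compactify it to $\widetilde T\to T$, with simple normal crossing boundary $D$. Let $t$ be a local equation of $D$. We measure forms by their coefficients in frames of $\Omega^1(\log D)$ and its conjugate.

\begin{prop}\label{decay}
There is $\epsilon>0$ such that, for each $m$, the form
$$\sum_{\xi\in P_\mu,\ \xi^2=-2m}\MQ\big(\sqrt v\,(\xi^{0,2}-\lambda\alpha)\big)$$
and the corresponding sums of the forms $\psi$ for $\partial_v$ and $\partial_\lambda$ are $O(|t|^\epsilon)$. The same holds for
$$\theta_\mu(\tau)=\sum_{\xi\in P_\mu}q^{-\xi^2/2}\MQ(\sqrt v\,\xi^{0,2}),\qquad v=\operatorname{Im}\tau.$$
The bounds hold for the sums of absolute values, locally uniformly in the parameters.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{(extension to the boundary)} Let $\mathcal P\supset\cF^1\supset\cF^2$ be Deligne's extension of $P\otimes\O$, with its Hodge subbundles. By \cite{S73,CKS86}, the Hodge metric is comparable to a smooth metric on $\mathcal P$ up to powers of $|\log|t||$. On sectors, it is comparable in the same way to a flat metric. By Lemma \ref{norms}, the identification of $\VV$ with $P^{0,2}$ therefore extends to a holomorphic map $\VV\to\mathcal P/\cF^1=(\cF^2)^*$.

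Let $\mathcal W\subset\C\oplus\mathcal P$ be the smooth subbundle of pairs $(\lambda,x)$ with $x\equiv\lambda\alpha$ modulo $\cF^1$. For a local holomorphic section $\omega$ of $\cF^2$, put
$$\langle\beta(\lambda,x),\omega\rangle=(x,\nabla\omega)-\lambda\,d(\alpha,\omega).$$
This is $\O$-linear in $\omega$. So $\beta$ is a smooth bundle map, defined on all of $\widetilde T$, from $\mathcal W$ to the logarithmic $1$-forms with values in $(\cF^2)^*$.

For $\sigma=\xi^{0,2}-\lambda\alpha$, differentiating $(\sigma,\omega)$ gives
$$\nabla^+\sigma=\beta(\lambda,\xi-\sigma).$$
By the Gauss equation, $R$ is a constant multiple of $\sum_a\beta(0,x_a)\wedge\overline{\beta(0,x_a)}$, where $(x_a)$ is a unitary basis of $P^{1,1}$. Thus every term of $\MQ$ and of $\psi$ contains a value of one of the smooth tensors
\begin{equation}\label{tensor}
\beta(w_1)\wedge\dots\wedge\beta(w_j)\wedge\overline{\beta(w_{j+1})}\wedge\dots\wedge\overline{\beta(w_l)},\qquad l\ge2p-1.
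\end{equation}
Here the exterior product is taken both in forms and in $(\cF^2)^*\oplus\overline{(\cF^2)^*}$.

\textbf{Step 2:} \emph{(the tensors \eqref{tensor} vanish on $D$)} It suffices to check this at a general point of a component $D_0$ of $D$. Near that point, $D_0$ maps into a stratum $W$. Write a local section of $U$ over $W$ as $u=\sum f_au_a$, with the $u_a$ flat, and extend the functions $f_a$ holomorphically. The $u_a$ are invariant flat sections of $P_\C$, so they are sections of $\mathcal P$.

Specialization to the limit mixed Hodge structure is a morphism of mixed Hodge structures \cite{S76}. Hence $u$ lies in $\cF^2$ along $D_0$. The resulting map $U_z\to\cF^2$ is injective, since $(u,\bar u)>0$ for $u\ne0$.

Choose a section $\omega$ of $\cF^2$ with $\omega-u\in t\mathcal P$. Along $D_0$ we have $\nabla\omega=\sum df_a\otimes u_a$ as a logarithmic form. By Lemma \ref{norms}, the restriction of $(\alpha,\omega)$ to $D_0$ is the pullback of the function $(\alpha(z),u(z))_z$ on $W$. Therefore, along $D_0$, the form $\langle\beta(w),\omega\rangle$ is a covector pulled back from $W$, for every $w$.

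Complete a basis of $U_z$ to a basis of $\cF^2$. Each component of \eqref{tensor} omits at most one of the $2p$ basis directions. So it contains at least $2p_z-1$ covectors pulled back from $W$. By \eqref{key}, the real dimension of $W$ is at most $2p_z-2$. Hence \eqref{tensor} vanishes.

\textbf{Step 3:} \emph{(summation)} A smooth tensor that vanishes on $D$ is $O(|t|^{1/p})$. So each summand is bounded by the product of $|t|^{1/p}$, a power of $|\log|t||$, a polynomial in $|\xi|$, and a Gaussian in $|\xi|$. For fixed $m$, this uses that $|\alpha|$ is bounded and that $|\xi|^2=4|\xi^{0,2}|^2+2m$. For $\theta_\mu$, the Gaussian is $\exp(-\pi v|\xi|^2)$. By the comparison with a flat metric, summing over the lattice costs only another power of $|\log|t||$.
\end{proof}

\subsection{Modularity}

\begin{prop}\label{modular}
The numbers $\NL_\mu(m)$ do not depend on the generic section $\alpha$, and they vanish for $m<0$. The series $\Theta_\mu$ converge on the upper half plane, and
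\begin{equation}\label{weil}
\Theta_\mu(-1/\tau)=(-1)^p\,r^{-b_2(S)/2}\,(\tau/i)^{(e(\Sigma)-e)/2}\sum_{\nu\in\sH/r\sH}\ee\Big(\frac{\mu\cdot\nu}r\Big)\Theta_\nu(\tau).
\end{equation}
\end{prop}

\begin{proof}
Let $I_m(v,\lambda)$ be the integral over $T^\circ$ of the first form in Proposition \ref{decay}. By that proposition, the integral converges and Stokes' theorem has no boundary term. So $I_m(v,\lambda)$ is constant.

Take $\lambda=1$ and let $v\to\infty$. By Lemma \ref{gap}, the part of the integral near the boundary is $O(v^p\exp(-\delta v))$ for some $\delta>0$. On the remaining compact set, the Thom form concentrates at the transverse zeros. Hence $I_m=\NL_\mu(m)$.

Taking $\lambda=0$ shows that this number does not depend on $\alpha$. If $m<0$, then $|\xi^{0,2}|^2\ge-m$, and letting $v\to\infty$ gives $I_m=0$. By absolute convergence,
$$\Theta_\mu(\tau)=\int_{T^\circ}\theta_\mu(\tau).$$
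Now $\theta_\mu$ is the pullback of the Kudla--Millson theta form of the even lattice $P(-1)$ \cite{KM90}. For its expression through the Mathai--Quillen form see \cite{B23}, and compare \cite{G18}. At each point it transforms with weight $\frac12\operatorname{rk}P$ under the Weil representation of $P(-1)$, whose negative index is $2p$. With the discriminant form of Section \ref{smooth}, and since $\theta_{-\mu}=\theta_\mu$, this is the law \eqref{weil}.
\end{proof}

\section{Deformation by gerbes}

We now realize the perturbation $\alpha$ on the moduli space of sheaves. Fix a coprime $c\in H^2(S,\ZZ)$ and a discriminant $\Delta$.

\subsection{Twisted spectral sheaves}
For $(b,\alpha)\in B\times V$, the class $\exp(2\pi i\alpha^b)$ defines an analytic $\O^*$-gerbe on $X$. We represent $\alpha^b$ by a cocycle of polynomials of degree less than $r$ in the tautological section, with trace zero on $\Sigma_b$. The sheaf of such polynomials is isomorphic to $\bigoplus_{j=1}^{r-1}L^{-j}$. It has no $H^0$ or $H^1$, so different choices are canonically equivalent.

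An \emph{$\alpha$-sheaf} over $b$ is a sheaf $G$ on $X$, twisted by this gerbe and by $c$, with the following properties:
\begin{itemize}
\item locally on $S$, it is a torsion free Higgs sheaf with characteristic polynomial $b$;
\item it is stable on a general fibre;
\item it has trivial determinant and discriminant $\Delta$.
\end{itemize}
The determinant is an untwisted line bundle because the cocycle is trace free. The discriminant is defined through the topological trivialization of the gerbe, and it is constant in families.

The cocycle is trivial over any Stein open subset of $C$. So, for any disc in $C$, we can describe $G$ as a pair of Higgs $c$-sheaves, over the disc and over its exterior. They are glued over an annulus after tensoring by a line bundle $\exp(2\pi ia)$, where $a$ is linear in $\alpha$. This line bundle is numerically trivial on the fibres, so it does not affect stability.

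Let $\cM\to C$ be the relative moduli space of stable Higgs sheaves on the fibres. Regluing it by this tensor product gives spaces $\cM_{b,\alpha}\to C$. All these definitions are $\C^*$-equivariant, so they make sense for $(b,\alpha)\in\VV$.

Suppose that $\Sigma_b$ is smooth. The $\alpha$-sheaves are then the sheaves $I\otimes\ell$ satisfying \eqref{GRR}, where $I$ is an ideal of finite colength and $\ell$ is a twisted line bundle. By the exponential sequence, a class $\xi$ with $\rho_*\xi=c+\binom r2L$ comes from a twisted line bundle exactly when $\xi_P^{0,2}=\alpha$. This fixes our sign convention for twisting. On $\Pic^0(\Sigma_b)=\Pic^0(S)$ the norm is multiplication by $r$. So exactly $r^{b_1(S)}$ of these line bundles give the trivial determinant.

Thus the triples $(b,\alpha,\ell)$ form a covering space of $T^\circ$. The $\alpha$-sheaves over $T^\circ$ form a manifold $\cH$, which is a union of relative Hilbert schemes of points over this covering space. Over a bounded part of $\VV$ only finitely many colengths occur, by \eqref{GRR} and Lemma \ref{norms}.

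\begin{prop}\label{family}
There is a separated quasi-smooth derived analytic space $\cL$ of $\alpha$-sheaves, of virtual dimension $p$, which is proper over a neighbourhood $\VV'$ of the zero section of $\VV$. The derived preimage of the zero section is $N_T$. Over $\VV'|_{T^\circ}$, the space underlying $\cL$ is all of $\cH$.
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{(charts)} Let $G_0$ be a point with $\alpha=0$. Choose the annulus so that over it the fibres of $\pi$ are smooth and $G_0$ is stable on them. Let $Q$ be a sufficiently negative $c$-twisted vector bundle on $S$. Then $V_0=\pi_*\mathcal Hom(Q,\rho_*G_0)$ is a vector bundle on $C$, and $G_0$ is a section of the relative Quot scheme of $V_0\otimes Q$ on $X\to C$.

Over the annulus and near this section, the Quot scheme is a principal bundle over $\cM$. Take a Stein neighbourhood of the section in $\cM$. For small $\alpha$, identify on it the direct images of $\mathcal Hom(Q,-)$ for the universal sheaf and for its twist by $\exp(2\pi ia)$. Do this holomorphically in the parameters, and by the identity at $\alpha=0$. This lifts the regluing to the Quot scheme.

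Reglue a neighbourhood of the section by this lift, and let $V_0$ vary in a versal family. We obtain a finite dimensional family of complex spaces over $C$. The relative Douady space of sections \cite{D66} is a smooth chart at $G_0$ for the stack of twisted sheaves. The conditions on the characteristic polynomial and on the determinant are analytic. Since the sheaves are simple, the charts define an analytic space near $N_T$.

This space is separated. Indeed, a family over a disc is determined by its restriction to the punctured disc. The separatedness of $\cM$ determines it outside finitely many fibres, Hartogs' theorem determines its reflexive hull, and flatness determines the subsheaf. As $N_T$ is compact, it has a neighbourhood $\cL$ that is proper over some $\VV'$.

\textbf{Step 2:} \emph{(obstruction theory)} The derived deformation theory of a coherent sheaf is local on $X$, and it is unchanged by tensoring with line bundles. So, relative to $B\times V$, the functor of twisted sheaves has tangent complex $\RHom_X(G,G)[1]$ and is compatible with Postnikov towers, as in the untwisted case. Its truncation is representable by Step 1. By the theorem of Porta--Yu \cite{PY20}, these three properties make it a derived analytic stack.

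Impose the characteristic polynomial and the determinant by derived fibre products. Over $\alpha=0$ we recover $N_k(c,\Delta)$ with its tangent complex \eqref{tangent}. So the resulting space is quasi-smooth near $\alpha=0$, of virtual dimension $(\dim B-p)+\dim V=\dim B$. Its base change to $T$ has virtual dimension $p$.

\textbf{Step 3:} \emph{(no sheaf is missed)} Over $\VV'$, the subset $\cL\cap\cH$ of $\cH$ is open, and it is closed by properness. Suppose that its complement $\cH'$ accumulates at the zero section. We may fix the colength $n$. The fibres $\Sigma_b^{[n]}$ are connected, so $\cH'$ lies over a union of components of the space of triples $(b,\alpha,\ell)$. We work locally on $T$, and restrict to the dense open set where all fibres of $\Sigma_b\to C$ are integral. There each $\ell$ is a section of $\cM_{b,\alpha}$.

Cutting off the regluing flow identifies $\cM_{b,\alpha}$ smoothly with $\cM$, and the complex structures converge on compact sets as $\alpha\to0$. Our sections lie in a compact set, because the Hitchin map is proper. Choose a K\"ahler form on $\cM$ whose class is a determinant line bundle twisted by a line bundle from $C$. It tames these complex structures for small $\alpha$. By Riemann--Roch, its degree on our sections depends only on $c$, $\Delta$ and $n$. So the sections have bounded volume.

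By Bishop's theorem \cite{B64}, they lie in a part of the relative cycle space that is proper over $\VV'$. Sections are Zariski open in the cycle space, so the closure of our components is analytic. Hence there is a holomorphic arc of such sections, over a punctured disc $\mathbb D^*$, that extends as an arc of cycles and has $\alpha(0)=0$.

This arc is a meromorphic section over $C\times\mathbb D$. After shrinking $\mathbb D$, it has finitely many indeterminacy points, all in $C\times\{0\}$. Move the annulus away from them. Near each of these points, pull back a universal sheaf to a resolution of the indeterminacy, push it forward to $S\times\mathbb D$, and take the reflexive hull. These local families glue, since $H^2(C\times\mathbb D,\O^*)=0$. After a base change and a twist by a line bundle from $C\times\mathbb D$, we obtain a flat extension of our family of sheaves $\ell$. Its central fibre is torsion free and stable on a general fibre of $\pi$.

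Now take the kernel of a general quotient supported on $n$ sections over $\mathbb D$. This is an arc in $\cH'$ with a limit in $N_T$. It must enter the neighbourhood $\cL$ of $N_T$, which is a contradiction. So $\cH'$ is empty after shrinking $\VV'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
By Proposition \ref{family}, $\deg[N_T]^{\vir}$ is the intersection number of $[\cL]^{\vir}$ with the zero section of $\VV$. By properness, we may replace the zero section by a small generic section $\alpha$.

There is no $\alpha(z)$-sheaf over a point $z\notin T^\circ$. Indeed, its pullback to each $Y_i$ would be a twisted sheaf of positive rank, and the determinant of that sheaf would show that the gerbe is torsion on $Y_i$. Then $\alpha(z)|_Y$ would be the $(0,2)$-part of a rational class, contrary to Definition \ref{generic}. So the intersection takes place in the manifold $\cH$.

On a fibre $\Sigma^{[n]}$ of $\cH$ we have, in $K$-theory,
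$$\RHom_X(G,G)=\RHom_\Sigma(I,I)-\RHom_\Sigma(I,I\otimes L^r).$$
The obstruction bundle has rank $2n$. Up to trivial summands, it is therefore the twisted tangent class
$$\mathsf T=\mathbf R\Gamma(\Sigma,L^r)-\RHom_\Sigma(I,I\otimes L^r).$$
By the formula of Carlsson--Okounkov \cite{CO12} and \eqref{eps},
$$\sum_nq^n\int_{\Sigma^{[n]}}c_{2n}(\mathsf T)=\prod_{n>0}(1-q^n)^{N\cdot(K_\Sigma-N)-e(\Sigma)}=q^{\varepsilon_k/24}\,\eta^{-\varepsilon_k}.$$
Each solution $(b,\xi)$ of $\xi_P^{0,2}=\alpha(b)$ thus contributes its sign times $r^{b_1(S)}\int_{\Sigma^{[n]}}c_{2n}(\mathsf T)$, where $n$ is determined by \eqref{GRR}.

The groups $H^2(\Sigma,\ZZ)$ and $H^2(S,\ZZ)$ have torsion subgroups of the same order. So averaging over the lifts of $c\in\sH$ amounts to counting the classes $\xi_P\in P_{c+\binom r2L}$. Finally, \eqref{GRR} gives
$$\frac\Delta{2r}-\frac r{24}\big(e+L\cdot(L-K)\big)=n-\frac{\xi_P^2}2-\frac{\varepsilon_k}{24}.$$
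By Proposition \ref{modular} the counts do not depend on $\alpha$, so we may sum over $\Delta$. Together with \eqref{degree}, this gives \eqref{NLformula}.\qed

\section{Removing the twist and proof of Theorem \ref{thm1}}

For $k\gg0$, define $\sZ_{k,c}$ for \emph{all} $c\in\sH/r\sH$ by \eqref{NLformula}. Put
$$G_{j,c}=\eta^{24jr^2(g-1)}\,\sZ_{12j,c}.$$
These series are defined for all $j\in\ZZ$ if $c$ is coprime, and for all $c$ if $j\ge j_0$, where $j_0$ is large.

\textbf{Step 1:} \emph{(for $j\ge j_0$, the vector $(G_{j,c})_c$ satisfies \eqref{T} and \eqref{S})} The law \eqref{T} follows from \eqref{GRR} and the congruence $\Delta\equiv-(r-1)c^2$ modulo $2r$, both of which are topological. By \eqref{eps}, $\sZ_{k,c}$ has weight
$$\tfrac12\big(e(\Sigma)-e-\varepsilon_k\big)=-\tfrac e2-kr^2(g-1).$$
So $G_{j,c}$ has weight $-e/2$. It remains to compare the signs in \eqref{weil} and \eqref{S}.

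Since $k=12j$ is even, we have $\binom r2L\equiv\binom r2K$ modulo $r$, and Riemann--Roch gives
$$p\equiv(r-1)\chi+\binom{r+1}3K^2\pmod2.$$
For $\mu=c+\binom r2K$ and $\nu=w+\binom r2K$, Wu's formula gives
$$\ee\Big(\frac{\mu\cdot\nu}r\Big)=\ee\Big(\frac{c\cdot w}r\Big)\,(-1)^{(r-1)(c^2+w^2)}\,(-1)^{\frac{r(r-1)^2}2K^2}.$$
Both $\binom{r+1}3$ and $r(r-1)^2/2$ are odd exactly when $r\equiv2$ modulo $4$, so the terms in $K^2$ cancel. The middle factor is absorbed by the sign in \eqref{NLformula}. What remains is $(-1)^{(r-1)\chi}$, as in \eqref{S}.

\textbf{Step 2:} \emph{(the recurrence is modular)} Let $J(\tau)$ be the modular invariant, and let $\mathbb F$ be the algebraic closure of $\C(J)$ in the field of Puiseux series. The Weil representation has finite image. So for $j\ge j_0$, the function $\eta^eG_{j,c}$ is modular for a subgroup of finite index, and it lies in $\mathbb F$.

Let $c$ be coprime. By Theorem \ref{thm2}, the translates of the sequence $(\eta^eG_{j,c})_{j\in\ZZ}$ span a finite dimensional space. The shift is invertible on this space, so its minimal polynomial $Q_c(x)$ satisfies $Q_c(0)\ne0$. In particular, a sequence in this space that vanishes for $j\ge j_0$ is zero. Hence $Q_c$ is also the monic polynomial of least degree that annihilates the terms with $j\ge j_0$. Its coefficients are the unique solution of a system of linear equations over $\mathbb F$, so they lie in $\mathbb F$.

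Multiply together the conjugates over $\C(J)$ of all the $Q_c$. We obtain a polynomial $Q\in\C(J)[x]$, with $Q(0)\ne0$, that annihilates $(G_{j,c})_{j\in\ZZ}$ for every coprime $c$.

\textbf{Step 3:} \emph{(conclusion)} Since $x$ is invertible modulo $Q$, we can write $1\equiv\sum_{j=j_0}^{j_1}a_jx^j$ modulo $Q$, with $a_j\in\C(J)$. Therefore
$$\sZ_c=G_{0,c}=\sum_{j=j_0}^{j_1}a_j\,G_{j,c}\qquad\text{for every coprime }c.$$
The right side is defined for all $c$, and it is meromorphic on the upper half plane. It satisfies \eqref{T} and \eqref{S} by Step 1. The last identity of Theorem \ref{thm1} follows from \eqref{S} by summing over $m$. This proves Theorem \ref{thm1}.\qed

\medskip
Steps 2 and 3 apply to any residue class of $k$ modulo $12$. For $S=F\times C$ and $A=K_C^{-1}$, our Higgs sheaves are quasimaps from $C$ to the Hitchin moduli space $\cM_x$ \cite{N23}. We obtain the following.

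\begin{cor}
For every $k\in\ZZ$ and every coprime $c$, the series $\sZ_{k,c}$ is a meromorphic modular form of weight $-e/2-kr^2(g-1)$. In particular, up to a power of $q$, the equivariant count of quasimaps from a fixed curve $C$ to the moduli space $\cM_x$ of $SL_r$ Higgs bundles of coprime degree is a meromorphic modular form of weight $(g(C)-1)\dim\cM_x$.\qed
\end{cor}

\end{document}
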